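\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\mc}{\mathcal}
\newcommand{\bM}{\mathbb M}
\newcommand{\bF}{\mathbb F}
\newcommand{\sW}{\mathsf W}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\End}{\mathrm{End}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\tint}{{\textstyle\int}}

\begin{document}
\title{Completeness of the quantum KdV charges}
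\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quantum KdV charges attached to a simple Lie algebra $\g$, acting on Verma modules over the $W$-algebra of $\g$. We prove that each graded component of a Verma module is the coregular representation of the algebra generated by the charges. This holds for every highest weight and every noncritical level, with one level excluded when $\g$ is not simply laced. Consequently, all joint eigenspaces are one-dimensional and the charges generate a maximal commutative algebra. For the Virasoro algebra we also treat irreducible modules. In particular, the quantum KdV charges have simple spectrum on every unitary irreducible highest weight module with central charge $c\ge 1$.
\end{abstract}
\maketitle

\section{Introduction}
Every highest weight module over the Virasoro algebra carries commuting operators
\[
I_1=L_0-\frac c{24},\quad I_3=2\sum_{n\ge1}L_{-n}L_n+L_0^2-\frac{c+2}{12}L_0+\frac{c(5c+22)}{2880},\quad I_5,\ \dots,
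\]
known as the quantum KdV charges \cite{SY,BLZ96}. Feigin and Frenkel \cite{FF96} proved their existence for generic central charge, and constructed analogous charges in the $W$-algebra of every simple Lie algebra $\g$.

This paper concerns the completeness of these charges: is a joint eigenvector determined, up to a scalar, by its eigenvalues? A positive answer is needed when the charges are used to label descendant states, as in the study of thermalization in conformal field theory \cite{DP}. It is also needed when states are matched with differential operators, as in the ODE/IM correspondence \cite{BLZ03,FF11}.

At $c=-2$ the charges can be diagonalized by free fermions \cite{DMS,MR}. By deformation one gets simple spectrum for generic central charge and highest weight, but no information about a prescribed pair. The Bethe ansatz of \cite{LV} and the large momentum analysis of \cite{CM} do not settle this question either. At special parameters eigenvalues do collide, and Jordan blocks appear; for $c=-2$ see \cite{MR,Zho}. To our knowledge, completeness has been open even for unitary Virasoro modules with $c>1$.

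\medskip

Our results are as follows. Let $h$ and $h^\vee$ be the Coxeter and dual Coxeter numbers of $\g$, and let $\mc W_\ka$ be the $W$-algebra of $\g$ at level $\ka-h^\vee$. Assume that $\ka\ne0$, and that $\ka\neq h^\vee/h$ if $\g$ is not simply laced.
\begin{itemize}
\item The charges exist at every such $\ka$ and have nondegenerate leading terms (Theorem \ref{thm:lead}).
\item For every highest weight, the dual of each graded component of the Verma module is cyclic over the algebra of charges, with an explicit cyclic vector. Hence all joint eigenspaces are one-dimensional, and any operator on the component that commutes with the charges is a polynomial in them. If the Verma module is irreducible, the algebra of charges is Frobenius (Theorems \ref{thm:global} and \ref{thm:verma}).
\item For the Virasoro algebra, suppose that $c$ is not of the form $1-6(p-q)^2/pq$ with distinct positive integers $p,q$. Then the quantum KdV model on every irreducible highest weight module is perfectly integrable in the sense of \cite{Lu20} (Theorem \ref{thm:vir}). In particular, its spectrum is simple on every unitary irreducible module with $c\ge1$.
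\end{itemize}
The irreducible modules of the minimal models are not covered, although their Verma modules are.

\medskip

The strategy comes from Lu's treatment of the $\mathfrak{gl}(1|1)$ Gaudin model \cite{Lu22}, which follows Mukhin, Tarasov and Varchenko \cite{MTV}. One assembles all the modules into a single free module over a polynomial ring. A degree argument, which is insensitive to the parameters, gives a cyclic vector. Then every specialization has one-dimensional eigenspaces, including those with Jordan blocks. For shift of argument subalgebras, a related degeneration to a principal nilpotent element appears in \cite{FFR}.

In \cite{Lu22,MTV} the input for the degree argument is the Bethe ansatz at generic parameters. We use the dispersionless limit instead. On the associated graded of a Verma module the charges become vector fields on a space of arcs in $\h/W$, and we show that they span the tangent space at one special arc. This is an algebraic version of Tsarev's generalized hodograph method \cite{Ts}. The spanning property follows from a differential equation for the leading terms of the charges. It is the equation for twisted periods studied by Dubrovin \cite{Dub} and by Feigin and Silantyev \cite{FS}.

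\medskip

Section \ref{sec:prelim} recalls $W$-algebras and their charges. Section \ref{sec:M} introduces the global Verma module and its filtration. The main theorems are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Roots and local functionals}
Let $\g$ be a simple Lie algebra of rank $r$, with Cartan subalgebra $\h$, Weyl group $W$, simple roots $\al_1,\dots,\al_r$, and highest root $\theta$. Put $\al_0=-\theta$. We identify $\h$ with $\h^*$ by the invariant form with $(\theta,\theta)=2$. Let $1=d_1\le\dots\le d_r=h-1$ be the exponents, and let $P_1,\dots,P_r$ be homogeneous generators of $\C[\h]^W$ with $\deg P_i=d_i+1$. Recall that $d_i+d_{r+1-i}=h$, and that $d_i<d_r$ for $i<r$. For $m\ge1$ set
\[
\mu(m)=\#\{i\mid d_i\equiv m \bmod h\}=\#\{i\mid d_i\equiv -m\bmod h\}.
\]
A Coxeter element has a regular eigenvector $a_0\in\h$ with eigenvalue $e^{2\pi\sqrt{-1}/h}$, see \cite{Ko}. We scale it so that
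\begin{equation}\label{eq:a0}
P_1(a_0)=\dots=P_{r-1}(a_0)=0,\qquad P_r(a_0)=1.
\end{equation}

Let $\mc D$ be the algebra of differential polynomials in an $\h$-valued field $b$, with derivation $\pa$. Write $b_\xi=(\xi,b)$ for $\xi\in\h$. The algebra $\mc D$ has two gradings: $\pa^nb_\xi$ has \emph{degree} $1$ and \emph{weight} $n+1$. Both gradings and the action of $W$ descend to the space of local functionals $\mc F=\mc D/\pa\mc D$. We denote the class of $A$ by $\tint A$. The \emph{leading term} of a nonzero element is its component of highest degree. The variational derivative $v=\delta\sigma/\delta b\in\h\otimes\mc D$ of $\sigma\in\mc F$ is defined by $\delta\sigma=\tint(v,\delta b)$. It vanishes only if $\sigma$ is the class of a constant.

\subsection{The \texorpdfstring{$W$}{W}-algebra}
For $\ka\in\C^\times$, let $\pi_\ka$ be the Heisenberg vertex algebra with modes
\[
[b_{\xi,m},b_{\eta,n}]=\ka\, m\,(\xi,\eta)\,\delta_{m+n,0}.
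\]
Its underlying space is $\mc D$. By Wick's theorem, the normally ordered product of $A$ and $B$ differs from $AB$ by terms of degree at most $\deg A+\deg B-2$. The formula $[\tint A,\tint B]=\tint A_{(0)}B$ makes $\mc F$ a Lie algebra. All these operations are polynomial in $\ka$.

For a root $\al$ put
\[
q_\al=2\ka-(\al,\al),\qquad T_\al=b_\al^2+q_\al\,\pa b_\al .
\]
Then $T_\al/(2\ka(\al,\al))$ is a Virasoro field. Let $\mc V_{\al,\ka}\subset\pi_\ka$ be the vertex subalgebra strongly generated by $T_\al$ and the $b_\xi$ with $\xi\perp\al$. For generic $\ka$ it is the kernel of the screening operator of $\al$. Here and below, ``generic'' means outside a countable set.

\begin{thm}[{\cite{FF96,FBZ,ACL}}]
There are elements $\sW^1,\dots,\sW^r\in\mc D[\ka]$, with $\sW^i$ of weight $d_i+1$ and leading term $P_i(b)$, which for every $\ka\ne0$ strongly generate a conformal vertex subalgebra $\mc W_\ka\subset\pi_\ka$. It is isomorphic to the universal $W$-algebra of $\g$ at level $\ka-h^\vee$. For generic $\ka$ we have $\mc W_\ka=\bigcap_{i=1}^r\mc V_{\al_i,\ka}$.\qed
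\end{thm}

Let $\mc A_\ka$ be either $\mc W_\ka$ or $\mc V_{\al,\ka}$. It has $r$ strong generators, whose leading terms $y_1,\dots,y_r\in\C[\h]$ have nonzero Jacobian. So the $\pa^ny_i$ freely generate a subalgebra $\mc D_y\subset\mc D$. For a monomial $f$ in the $\pa^ny_i$, let $\tilde f\in\mc A_\ka$ be the corresponding normally ordered monomial in the strong generators, taken in a fixed order. Choose monomials $f_a$ whose classes form a basis of $\mc D_y/\pa\mc D_y$.

\begin{lem}\label{lem:basis}
The functionals $\tint f_a\in\mc F$ are linearly independent. For every $\ka\ne0$ they are the leading terms of a basis $\{\tint\tilde f_a\}$ of $\tint\mc A_\ka$.
\end{lem}
\begin{proof}
For $f\in\mc D_y$ the chain rule gives
\begin{equation}\label{eq:chain}
\frac{\delta f}{\delta b}=\sum_{i=1}^r\frac{\delta f}{\delta y_i}\,\nabla y_i .
\end{equation}
If $\tint f=0$ in $\mc F$, then $f$ has no constant term and all $\delta f/\delta y_i$ vanish. Hence $f\in\pa\mc D_y$, which proves independence. The elements $\tilde f$ span $\mc A_\ka$ and have the independent leading terms $f$. Induction on the degree now shows that $\mc A_\ka$ is spanned by the $\tilde f_a$ and $\pa\mc A_\ka$.
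\end{proof}

Thus, in each weight, the spaces $\tint\mc A_\ka$ form a subbundle of a trivial vector bundle over $\C^\times$.

\subsection{Quantum KdV charges}\label{sec:charges}
The charges are the local functionals annihilated by the screening operators of $\al_0,\dots,\al_r$.

\begin{thm}[\cite{FF96}]\label{thm:FF}
For generic $\ka$, the space of charges equals $\tint\mc W_\ka\cap\tint\mc V_{\al_0,\ka}$. It is a commutative Lie algebra, and its component of weight $m+1$ has dimension $\mu(m)$ for all $m\ge1$.\qed
\end{thm}

The component of weight $m+1$ is a rational function of $\ka$ with values in a Grassmannian, so it extends uniquely to $\C^\times$. We write $\mc I_m(\ka)$ for the resulting subspace and call its elements the \emph{charges of spin $m$}. These subspaces form a subbundle of rank $\mu(m)$. By continuity and Lemma \ref{lem:basis}, for every $\ka\neq0$ the charges commute with each other and lie in $\tint\mc W_\ka$ and in $\tint\mc V_{\al_i,\ka}$ for $0\le i\le r$.

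Charges act on modules by zero modes on the cylinder. We recall the construction from \cite{Zhu} and \cite[Chapter 6]{FBZ}. Write $Y(A,z)=\sum_nA_nz^{-n-\mathrm{wt}A}$. Let $\mathsf R=1+\frac12L_1+\cdots$ be the series in $L_1,L_2,\dots$ that implements the change of coordinate $t\mapsto e^t-1$. The fields
\[
Y^{\rm cyl}(A,x)=\sum_n(\mathsf RA)_n\,e^{-nx}
\]
satisfy $Y^{\rm cyl}(\pa A,x)=\pa_xY^{\rm cyl}(A,x)$, and their operator product expansions in $x$ are those of the fields $Y(A,z)$ in $z$. Therefore
\[
I=\tint A\ \longmapsto\ \hat I=(\mathsf RA)_0
\]
is a representation of the Lie algebra $\tint\mc W_\ka$ which preserves the grading of the module.

On the contragredient module, $A_0$ acts by the transpose of $(e^{L_1}(-1)^{L_0}A)_0$, see \cite{FHL}. The substitution $t\mapsto-t$ sends $w=e^t-1$ to $-w/(1+w)$, so $e^{L_1}(-1)^{L_0}\mathsf R=\mathsf R(-1)^{L_0}$. It follows that
\begin{equation}\label{eq:dual}
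I\in\mc I_m(\ka)\ \text{ acts on the contragredient module by }\ (-1)^{m+1}\hat I^{\,t}.
\end{equation}

\section{The module \texorpdfstring{$\bM$}{M} and Verma modules}\label{sec:M}
\subsection{Definition of \texorpdfstring{$\bM$}{M}}
Let $\bF=\C[b_{\xi,-n}\mid \xi\in\h,\ n\ge0]$ be the Fock module over $\pi_\ka$ in which the zero modes are variables. The variable $b_{\xi,-n}$ has degree $1$ and \emph{grade} $n$. We filter $\bF$ by degree, and a subscript $N$ denotes the component of grade $N$. Define the \emph{global Verma module} $\bM$ as the $\mc W_\ka$-submodule of $\bF$ generated by $1$. Set
\[
z_i=\sW^i_0\cdot1,\qquad Z=\C[z_1,\dots,z_r].
\]
The $z_i$ are polynomials in the zero modes, so multiplication by $Z$ commutes with $\mc W_\ka$. Introduce the $\h$-valued series $b(z)=\sum_{n\ge0}b_{-n}z^n$, and write
\[
p_i(z)=P_i(b(z))=\sum_{n\ge0}p_{i,n}z^n .
\]
The element $p_{i,n}\in\bF$ has degree $d_i+1$ and grade $n$.

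\begin{lem}\label{lem:free}
The ring $Z$ is a polynomial ring in $z_1,\dots,z_r$. The ordered monomials in $\sW^i_{-n}$, $n\ge1$, applied to $1$ form a basis of $\bM$ over $Z$. We have $\gr\bM=\C[p_{i,n}\mid n\ge0]$.
\end{lem}
\begin{proof}
The Zhu algebra of $\mc W_\ka$ is generated by the $\sW^i$, so $\bM_0=Z$. The ordered monomials span $\bM$ over $Z$ by the PBW theorem for $W$-algebras, see \cite{Ar}. For $n\ge0$, the operator $\sW^i_{-n}$ acts on $\gr\bF$ as multiplication by $p_{i,n}$. The $p_{i,n}$ are algebraically independent, because $(P_1,\dots,P_r)$ is \'etale at regular points. All the claims follow.
\end{proof}

Let $\ell_N:\bM_N\to Z$ be the coefficient of $(\sW^r_{-1})^N\cdot1$ in this basis.

\subsection{Verma modules}
For $\chi\in\C^r$, the quotient
\[
M(\chi)=\bM\Big/\sum_i(z_i-\chi_i)\bM
\]
is the Verma module of highest weight $\chi$. The functional $\ell_N$ descends to $M(\chi)_N$. By Lemma \ref{lem:free}, the associated graded for the quotient filtration is
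\[
\gr M(\chi)=\mc O:=\C[p_{i,n}\mid 1\le i\le r,\ n\ge1],
\]
independently of $\chi$. We regard $\mc O$ as the quotient of $\gr\bM$ by the $p_{i,0}$, that is, as the ring of functions on arcs through the origin of $\h/W$. Note that $p_{r,1}^N$ is the only monomial of maximal degree $Nh$ in $\mc O_N$.

\subsection{Symbols of the charges}
For $I\in\mc I_m(\ka)$, the component of $I$ of degree $m+1$ contains no derivatives. It has the form $\tint f_I(b)$, where $f_I\in\C[\h]^W$ is homogeneous of degree $m+1$. Let $X_I$ be the derivation of $\bF$ given by
\begin{equation}\label{eq:X}
X_I\,b(z)=\ka\, z\pa_z\nabla f_I(b(z)).
\end{equation}
Let $o$ be the arc at which $p_{r,1}=1$ and all other $p_{i,n}$ vanish.

\begin{lem}\label{lem:symbol}
Let $I\in\mc I_m(\ka)$ and $\varepsilon_I=\hat I\cdot1\in Z$.
\begin{enumerate}
\item The operator $\hat I-\varepsilon_I$ raises the filtration of $M(\chi)$ by at most $m-1$. The operator it induces on $\mc O$ is the derivation induced by $X_I$.
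\item The value of $X_I\,p_i(z)$ at $o$ is
\[
\frac{\ka m}{h}\,(\nabla P_i,\nabla f_I)(a_0)\;z^{(d_i+m)/h}.
\]
Here $(\nabla P_i,\nabla f_I)(a_0)=0$ unless $h$ divides $d_i+m$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $I=\tint A$ with $A\in\mc W_\ka$ of weight $m+1$. The operator $\mathsf R-1$ lowers the weight, and the degree never exceeds the weight. Thus $\mathsf RA-f_I(b)$ has degree at most $m$.

The zero mode of an element of degree $d$ is a sum of normally ordered products of $d$ modes with total index zero. A product without positive modes involves only zero modes. In $\hat I$, such products add up to $\varepsilon_I$. A product with $s\ge1$ positive modes raises the degree on $\bF$ by $d-2s$. So $\hat I-\varepsilon_I$ raises the degree by at most $m-1$, and its top part comes from $f_I$ with $s=1$. That part is \eqref{eq:X}. The operator is $Z$-linear and preserves $\bM$, which proves (1).

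The $1$-form $(\nabla P_i,\Hess(f_I)\,db)$ on $\h$ is $W$-invariant. By \cite{So} it equals $\sum_jA_{ij}(P_1,\dots,P_r)\,dP_j$ for some polynomials $A_{ij}$. Therefore
\[
X_I\,p_i(z)=\ka\sum_jA_{ij}(p(z))\,z\,p_j'(z),
\]
and the value at $o$ is $\ka zA_{ir}(0,\dots,0,z)$. Now evaluate the $1$-form at the point $ta_0$ on the vector $ta_0$. By Euler's identity and \eqref{eq:a0},
\[
m\,t^{d_i+m}(\nabla P_i,\nabla f_I)(a_0)=h\,t^hA_{ir}(0,\dots,0,t^h).
\]
This gives both claims of (2).
\end{proof}

\section{Main theorems}\label{sec main}\label{sec:main}
From now on we assume that
\begin{equation}\label{eq:level}
\ka\ne0,\qquad\text{and}\qquad \ka\ne h^\vee/h\ \text{ if $\g$ is not simply laced}.
\end{equation}

\subsection{Normalized charges}
\begin{thm}\label{thm:lead}
For every $m\ge1$ the map
\[
\mc I_m(\ka)\to\C^{\mu(m)},\qquad I\mapsto\big((\nabla P_i,\nabla f_I)(a_0)\big)_{i:\ h\mid d_i+m},
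\]
is an isomorphism.
\end{thm}

So for $1\le i\le r$ and $n\ge1$ there is a unique charge $I_{i,n}$ of spin $nh-d_i$ such that
\begin{equation}\label{eq:norm}
(\nabla P_j,\nabla f_{I_{i,n}})(a_0)=\delta_{ij},\qquad 1\le j\le r .
\end{equation}
These charges form a basis of the space of all charges. They are regular in $\ka$ on the set \eqref{eq:level}.

\subsection{The algebra of charges}
Let $K$ be a finite-dimensional space and $\mc A\subset\End(K)$ a commutative unital algebra. We call $K$ \emph{cocyclic} if $K^*$ is a cyclic $\mc A$-module. In that case $K$ is isomorphic to the coregular representation $\mc A^*$. Submodules of cocyclic modules are cocyclic. If $K$ is both cyclic and cocyclic, then $\mc A\cong K\cong\mc A^*$, so $\mc A$ is a Frobenius algebra. As in \cite{Lu20}, we then say that $K$ is \emph{perfectly integrable}.

Let $\mc B_N\subset\End_Z(\bM_N)$ be the unital $Z$-algebra generated by all the charges. Let $\mc B_{N,\chi}$ be its image in $\End(M(\chi)_N)$.

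\begin{thm}\label{thm:global}
The map
\[
\mc B_N\to\mathrm{Hom}_Z(\bM_N,Z),\qquad B\mapsto\ell_N\circ B,
\]
is an isomorphism. The $Z$-algebra $\mc B_N$ is generated by the $\hat I_{i,n}$ with $n\le N$.
\end{thm}

\begin{thm}\label{thm:verma}
The following statements hold for every $\chi\in\C^r$ and every $N\ge0$.
\begin{enumerate}
\item The functional $\ell_N$ is nonzero on every joint eigenvector of the $\hat I_{i,n}$, $n\le N$, in $M(\chi)_N$. In particular, every joint eigenspace is one-dimensional.
\item The module $M(\chi)_N$ is the coregular representation of $\mc B_{N,\chi}$.
\item The algebra $\mc B_{N,\chi}$ is its own centralizer in $\End(M(\chi)_N)$. Its dimension is the number of $r$-tuples of partitions of total size $N$.
\item If $M(\chi)$ is irreducible, then $M(\chi)_N$ is perfectly integrable.
\end{enumerate}
\end{thm}

\subsection{The Virasoro algebra}\label{sec:vir}
Let $\g=\mathfrak{sl}_2$ and $\al=\al_1=-\al_0$. Then $\mc W_\ka$ is the Virasoro vertex algebra generated by $T=T_\al/4\ka$, with central charge $c=13-6\ka-6/\ka$. Every $c\in\C$ occurs. By Theorem \ref{thm:lead}, for each $n\ge 1$ there is a unique charge
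\[
I_{2n-1}=\tint(T^n+\text{terms with derivatives of $T$}).
\]
Its coefficients in the basis of Lemma \ref{lem:basis}, written in terms of $T$, lie in $\mathbb Q[\ka,\ka^{-1}]$. The isomorphism $\pi_{1/\ka}\to\pi_\ka$, $b\mapsto-b/\ka$, matches the Virasoro fields of $\al$ and also those of $-\al$. Hence these coefficients are invariant under $\ka\mapsto1/\ka$, and so they lie in $\mathbb Q[c]$.

Write $M(c,\Delta)$ for the Verma module with highest weight vector $v$ of conformal weight $\Delta$, and $L(c,\Delta)$ for its irreducible quotient.

\begin{thm}\label{thm:vir}
Suppose that $c\ne1-6(p-q)^2/pq$ for all distinct positive integers $p,q$. Then $L(c,\Delta)_N$ is perfectly integrable for every $\Delta\in\C$ and every $N\ge0$.
\end{thm}

\begin{cor}\label{cor:unitary}
Let $c\ge1$ and $\Delta\ge0$. Then $I_1,I_3,\dots,I_{2N-1}$ are simultaneously diagonalizable on $L(c,\Delta)_N$, and their joint spectrum is simple.
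\end{cor}
\begin{proof}
The module is unitary, see \cite{KR}. The charges have real coefficients and odd spin, so they are self-adjoint by \eqref{eq:dual}. The first $N$ of them generate the whole algebra of charges by Theorem \ref{thm:global}. The joint eigenspaces are one-dimensional by Theorem \ref{thm:vir}.
\end{proof}

\begin{eg}
In the basis $L_{-2}v$, $L_{-1}^2v$ of $M(c,\Delta)_2$, the charge $I_3$ differs by a scalar from
\[
\begin{pmatrix}c&12\Delta\\6&4\end{pmatrix}.
\]
Its eigenvalues collide on the parabola $(c-4)^2+288\Delta=0$. The entry $6$, which is the symbol of $I_3$, forces a Jordan block there.
\end{eg}

\begin{rem}
For $\mathfrak{sl}_2$ the derivations $X_I$ are the flows $p(z)\mapsto z\pa_z\,p(z)^n$, up to scalars. Their transposes are Lehn's operators \cite{Le} of multiplication by tautological Chern characters on the cohomology of the Hilbert schemes of points of $\C^2$. So in this case Lemma \ref{lem:kernel} below is equivalent to the known fact that these classes generate the cohomology ring.
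\end{rem}

\begin{rem}
Theorem \ref{thm:vir} needs some restriction on $c$. The module $L(-2,0)$ is the space of $SL_2$-invariants in the Fock space of symplectic fermions $\psi^\pm$, see \cite{Ka}, and the charges are bilinear in $\psi^\pm$, see \cite{DMS}. They act by scalars on the span of the sixteen vectors $\psi^\pm_{-1}\psi^\pm_{-2}\psi^\pm_{-3}\psi^\pm_{-4}|0\rangle$. This span contains two independent invariants.
\end{rem}

\section{Proof of main theorems}\label{sec:proof}
\subsection{Leading terms of the charges}
Fix a value $\ka_0$ satisfying \eqref{eq:level}. Call it \emph{special} if $\g$ is simply laced and $\ka_0=1$. This is the case in which all $q_\al$ vanish. Set $\gamma_\al=1$ if $\ka_0$ is special, and $\gamma_\al=q_\al(\ka_0)/(\al,\al)$ otherwise. For regular $b\in\h$, define symmetric operators $C_\xi=C_\xi(b)$ on $\h$ by
\[
C_\xi\,\eta=\sum_{\al>0}\gamma_\al\frac{(\al,\xi)(\al,\eta)}{(\al,b)}\,\al .
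\]
It is classical that $[C_\xi,C_\eta]=0$ for any $W$-invariant function $\gamma$, see \cite{Dun,Ve}. By Schur's lemma,
\begin{equation}\label{eq:unit}
C_\xi\eta=C_\eta\xi,\qquad C_\xi(b)\,b=H\xi,\qquad H=\frac1r\sum_{\al>0}\gamma_\al(\al,\al).
\end{equation}
We have $H=h$ if $\ka_0$ is special, and $H=\ka_0h-h^\vee$ otherwise. In both cases $H\ne0$.

\begin{lem}\label{lem:diag}
There exist a regular point $a\in\h$ and an orthonormal basis $e_1,\dots,e_r$ of $\h$ such that $C_\xi(a)e_i=\la_i(\xi)e_i$ for all $\xi$. Moreover, $\la_i(e_j)\ne0$ if and only if $i=j$.
\end{lem}
\begin{proof}
The function $\gamma$ takes at most two values. If it is a complex multiple of a real function, take any real regular $a$ and diagonalize commuting real symmetric matrices.

Otherwise its two values are linearly independent over $\mathbb R$. Number the simple roots so that each set $\{\al_1,\dots,\al_i\}$ is connected in the Dynkin diagram. Let $\Phi_i$ be the root subsystem it generates, and let $\pr_i$ be the orthogonal projection onto its span. Let $\varpi_j$ be the basis dual to the $\al_j$. Put $\xi_i=\sum_{j\le i}t^j\varpi_j$ and $a=\xi_r$. As $t\to+\infty$, the ratio $(\al,\xi_i)/(\al,a)$ tends to $1$ for $\al\in\Phi_i$ and to $0$ for all other roots. So $C_{\xi_i}(a)$ tends to $H_i\pr_i$, where
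\[
H_i=\frac1i\sum_{\al\in\Phi_i,\ \al>0}\gamma_\al(\al,\al)\ne0 .
\]
For large $t$, the symmetric operator $\sum_iC_{\xi_i}(a)/H_i$ therefore has distinct eigenvalues. Its normalized eigenvectors form the required basis.

For $i\ne j$, the identity $C_{e_i}e_j=C_{e_j}e_i$ gives $\la_i(e_j)=0$. Since $\la_i(a)=H\neq0$, we get $\la_i(e_i)\ne0$.
\end{proof}

Let $Y_\xi$ be the derivation of $\mc D[b_\al^{-1}\mid\al>0]$ which commutes with $\pa$ and satisfies $Y_\xi b=C_\xi\pa b$.

\begin{lem}\label{lem:conserved}
Let $\sigma$ be the leading term of a nonzero charge $I\in\mc I_m(\ka_0)$, and let $v=\delta\sigma/\delta b$. Then
\begin{equation}\label{eq:transport}
Y_\xi v=C_\xi\,\pa v,\qquad \xi\in\h .
\end{equation}
\end{lem}
\begin{proof}
Let $d=\deg\sigma$. By Lemma \ref{lem:basis}, $\sigma$ is represented by a differential polynomial in the $P_i$. So $\sigma$ is $W$-invariant, and \eqref{eq:chain} shows that $(\al,v)$ is divisible by $b_\al$ for every root $\al$. Set
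\[
\omega_\al=\gamma_\al\int\frac{(\al,v)}{b_\al}\,\pa b_\al\in\mc F .
\]
Then $\omega_{-\al}=-\omega_\al$, and $w\,\omega_\al=\omega_{w\al}$ for $w\in W$.

Extend $I$ to a section $I(\ka)\in\mc I_m(\ka)$ regular at $\ka_0$. Let $J$ be the component of degree $d-1$ of $I$ if $\ka_0$ is not special, and of $\frac{dI}{d\ka}(\ka_0)$ if it is special. We claim that
\begin{equation}\label{eq:cocycle}
J-s_\al J=\omega_\al,\qquad \al\in\{\al_0,\dots,\al_r\}.
\end{equation}

Fix such an $\al$, and expand $I(\ka)=\sum_at_a(\ka)\tint\tilde f_a$ in the basis of $\tint\mc V_{\al,\ka}$. The functions $t_a$ are regular at $\ka_0$, and $t_a(\ka_0)=0$ if $\deg f_a>d$. We have $\sigma=\tint f$ with $f=\sum_{\deg f_a=d}t_a(\ka_0)f_a$.

The reflection $s_\al$ is an automorphism of $\pi_\ka$. It changes the sign of $q_\al$ in $T_\al$ and fixes the other generators of $\mc V_{\al,\ka}$. Put $y=b_\al^2$. Normal ordering corrections lower the degree by at least two, so
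\[
\tint\tilde f_a-s_\al\tint\tilde f_a=2q_\al\Big(\int\frac{\delta f_a}{\delta y}\,\pa b_\al+\text{terms of degree at most }\deg f_a-3\Big),
\]
where the expression in parentheses is polynomial in $\ka$. Hence $I(\ka)-s_\al I(\ka)=2q_\al G(\ka)$ with $G$ regular at $\ka_0$. By \eqref{eq:chain}, the component of $G(\ka_0)$ of degree $d-1$ is
\[
\int\frac{\delta f}{\delta y}\,\pa b_\al=\frac1{2(\al,\al)}\int\frac{(\al,v)}{b_\al}\,\pa b_\al .
\]
If $\ka_0$ is not special, evaluation at $\ka_0$ gives \eqref{eq:cocycle}. If it is special, then $q_\al=2(\ka-1)$, and differentiation at $\ka=1$ gives \eqref{eq:cocycle}.

The element $\Omega=\frac12\sum_{\al>0}\omega_\al$ also satisfies $\Omega-s_{\al_i}\Omega=\omega_{\al_i}$ for $1\le i\le r$. Thus $J-\Omega$ is $W$-invariant, and \eqref{eq:cocycle} for $\al_0=-\theta$ becomes
\[
-\omega_\theta=\Omega-s_\theta\Omega=\sum_{\al>0,\ (\al,\theta)>0}\omega_\al .
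\]
We have $(\theta,\theta)=2$, and $(\al,\theta)\in\{0,1\}$ for all other positive roots. So the $W$-equivariant linear map $\xi\mapsto\sum_{\al>0}(\al,\xi)\,\omega_\al$ vanishes at $\theta$. Since $\h$ is irreducible, it vanishes identically. This means that $\tint(v,C_\xi\pa b)=0$ for all $\xi$.

Finally, take the variational derivative of this identity. The linearization of $v$ is self-adjoint, so it contributes $Y_\xi v$. The linearization of $C_\xi\pa b$ is $\pa\circ C_\xi$, so it contributes $-C_\xi\pa v$.
\end{proof}

The last step of the next proof is a standard fact about conservation laws of the Hopf equation, cf.\ \cite{LZ}.

\begin{lem}\label{lem:noder}
Suppose $v\in\h\otimes\mc D$ satisfies \eqref{eq:transport}, and every monomial of $v$ contains a derivative. Then $v=0$.
\end{lem}
\begin{proof}
Assume $v\ne0$. Take $a$ and $e_i$ from Lemma \ref{lem:diag}, and substitute $b=a+\sum_iu^ie_i$. Expand by degree in the variables $\pa^nu^i$:
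\[
v=v_p+v_{p+1}+\cdots,\qquad C_\xi=C^0_\xi+C^1_\xi+\cdots,\qquad Y_\xi=Y_\xi^0+Y_\xi^1+\cdots .
\]
Here $v_p=\sum_iv_p^ie_i\ne0$ and $p\ge1$. Let $\pa_j$ act as $\pa$ on $u^j$ and its derivatives, and by zero on the other variables. Then $Y^0_\xi=\sum_j\la_j(\xi)\pa_j$, and \eqref{eq:transport} in degree $p$ reads
\[
\sum_{j\ne i}\big(\la_j(\xi)-\la_i(\xi)\big)\,\pa_jv_p^i=0 .
\]
The $\la_j$ are linearly independent. Hence $\pa_jv^i_p=0$ for $j\ne i$, so $v_p^i$ depends only on $u^i$ and its derivatives.

Next take $\xi=a$. Then $Y_a^0=H\pa$ and $C_a^0=H$, so \eqref{eq:transport} in degree $p+1$ is $Y_a^1v_p=C_a^1\pa v_p$. Choose $i$ with $g:=v^i_p\ne0$. Set $u^j$ and its derivatives to zero for all $j\ne i$, and write $u_n=\pa^nu^i$. The components $v_p^j$ with $j\neq i$ then vanish, and
\[
(C_a^1e_i,e_i)=-u_0\sum_{\al>0}\gamma_\al\frac{(\al,e_i)^3}{(\al,a)}=-\la_i(e_i)\,u_0 .
\]
Since $\la_i(e_i)\ne0$, the $i$-th component of the equation becomes $Dg=0$, where
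\[
D=\sum_{n\ge1}\big(\pa^n(u_0u_1)-u_0u_{n+1}\big)\frac{\pa}{\pa u_n}
=\sum_{n\ge1}\sum_{k=1}^n\binom nk u_ku_{n+1-k}\frac{\pa}{\pa u_n}.
\]
Let $u_1^sg_0$ be the part of $g$ of highest degree in $u_1$. The coefficient of $u_1^{s+1}$ in $Dg$ is
\[
\Big(s+\sum_{n\ge2}(n+1)\,u_n\frac{\pa}{\pa u_n}\Big)g_0 .
\]
Every monomial of $u_1^sg_0$ contains a derivative, so this operator multiplies each monomial of $g_0$ by a positive integer. This contradicts $Dg=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lead}]
Let $I\in\mc I_m(\ka_0)$ be nonzero, with leading term $\sigma$ of degree $d$. Then $\delta\sigma/\delta b\neq0$, and each of its monomials contains exactly $m+1-d$ derivatives. Lemmas \ref{lem:conserved} and \ref{lem:noder} give $d=m+1$, that is, $f_I\ne0$.

For $v=\nabla f_I$, equation \eqref{eq:transport} says that $\Hess(f_I)$ commutes with $C_\xi$. Apply both products to the vector $b$. Using \eqref{eq:unit} and $\Hess(f_I)\,b=m\nabla f_I$, we obtain
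\[
\pa_\xi\nabla f_I=\frac mH\,C_\xi\nabla f_I,\qquad \xi\in\h,
\]
where $\pa_\xi$ is the directional derivative on $\h$. This is a first order linear system for $\nabla f_I$, with coefficients holomorphic near the regular point $a_0$. A solution vanishing at $a_0$ vanishes identically, so $\nabla f_I(a_0)\ne0$.

The vectors $\nabla P_i(a_0)$ form a basis of $\h$. Thus $(\nabla P_i,\nabla f_I)(a_0)\ne0$ for some $i$, and then $h$ divides $d_i+m$ by Lemma \ref{lem:symbol}. So the map in the theorem is injective. Both spaces have dimension $\mu(m)$.
\end{proof}

\subsection{Verma modules}
Let $X_{i,n}$ be the derivation of $\mc O$ attached to $I_{i,n}$. It preserves the grade and raises the degree by $nh-d_i-1$. This number is positive unless $(i,n)=(r,1)$. The derivation $X_{r,1}$ is a multiple of the grading operator.

\begin{lem}\label{lem:kernel}
Suppose $g\in\mc O_N$ is annihilated by all $X_{i,n}$ with $n\le N$ and $(i,n)\ne(r,1)$. Then $g$ is a multiple of $p_{r,1}^N$.
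\end{lem}
\begin{proof}
The monomial $p_{r,1}^N$ is annihilated by these derivations, since it has maximal degree. After subtracting a multiple of it, we may assume that $g(o)=0$.

Regard the $X_{i,n}$, $n\le N$, as vector fields on the affine space with coordinates $p_{i,n}$, $1\le n\le N$. By Lemma \ref{lem:symbol} and \eqref{eq:norm}, the value of $X_{i,n}$ at $o$ is a nonzero multiple of $\pa/\pa p_{i,n}$. So these fields span the tangent space at $o$. If $g\ne0$, it vanishes at $o$ to some exact order $s\ge1$, and some $X_{i,n}g$ vanishes there to order exactly $s-1$. This is impossible, because every $X_{i,n}g$ is a scalar multiple of $g$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:global} and \ref{thm:verma}]
Let $\mc B'_N\subset\mc B_N$ be the $Z$-subalgebra generated by the $\hat I_{i,n}$ with $n\le N$. Let $w\in M(\chi)_N$ be an eigenvector of $\mc B_N'$, with leading term $g\in\mc O_N$. For $I=I_{i,n}$ with $n\le N$, the vector $(\hat I-\varepsilon_I)w$ is a multiple of $w$, so its degree does not exceed that of $w$. By Lemma \ref{lem:symbol}, $X_{i,n}g=0$ whenever $(i,n)\ne(r,1)$. Lemma \ref{lem:kernel} now gives $\ell_N(w)\ne0$. This proves part (1) of Theorem \ref{thm:verma}.

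The common kernel of the functionals $\ell_N\circ B$, $B\in\mc B'_N$, is a $\mc B'_N$-submodule of $M(\chi)_N$ on which $\ell_N$ vanishes. It contains no eigenvector, so it is zero. Hence these functionals span $M(\chi)_N^*$ for every $\chi$. By Nakayama's lemma,
\[
\ell_N\circ\mc B'_N=\mathrm{Hom}_Z(\bM_N,Z).
\]
Let $B\in\End_Z(\bM_N)$ commute with $\mc B'_N$. Choose $B'\in\mc B_N'$ with $\ell_NB=\ell_NB'$. Then $\ell_NB''(B-B')=\ell_N(B-B')B''=0$ for all $B''\in\mc B'_N$, and so $B=B'$. This shows that $\mc B_N=\mc B'_N$ and that $B\mapsto\ell_NB$ is injective, which proves Theorem \ref{thm:global}. The same argument in $M(\chi)_N$ proves parts (2) and (3) of Theorem \ref{thm:verma}.

Suppose $M(\chi)$ is irreducible. Its contragredient is an irreducible highest weight module with the same graded dimension, so it is a Verma module $M(\chi')$. The space $M(\chi')_N$ is cocyclic by part (2). By \eqref{eq:dual}, $M(\chi)_N$ is then cyclic, which proves part (4).
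\end{proof}

\subsection{Irreducible Virasoro modules}
We use the notation of Section \ref{sec:vir}. Put $a_n=b_{\al,n}/\sqrt{2\ka}$ for $n\neq0$, and $\varrho=(\ka-1)/\sqrt{2\ka}$. The Fock module $F(P,\varrho)$ is the space $F=\C[a_{-1},a_{-2},\dots]$ with the action
\begin{equation}\label{eq:fock}
L_n=\frac12\sum_{k\ne0,n}a_ka_{n-k}+(P-n\varrho)\,a_n\quad(n\ne0),\qquad
L_0=\sum_{k>0}a_{-k}a_k+\frac{P^2-\varrho^2}2 .
\end{equation}
It has $c=1-12\varrho^2$ and $\Delta=(P^2-\varrho^2)/2$. The transposition $a_n\mapsto a_{-n}$ shows that its contragredient is $F(P,-\varrho)$.

Let $\phi:M(c,\Delta)\to F(P,\varrho)$ be the homomorphism with $v\mapsto1$. In the PBW and monomial bases, its determinant in grade $N$ is a nonzero constant times
\begin{equation}\label{eq:det}
\prod_{j,l\ge1,\ jl\le N}(P-P_{j,l})^{\mathsf p(N-jl)},\qquad P_{j,l}=\frac{l-j\ka}{\sqrt{2\ka}},
\end{equation}
where $\mathsf p$ is the partition function, see \cite{TK} and \cite[Chapter 8]{IK}.

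\begin{lem}\label{lem:even}
Each charge $I_{2n-1}$ acts by the same operator on $F(P,\varrho)$ and on $F(P,-\varrho)$.
\end{lem}
\begin{proof}
The reflection $s_\al$ interchanges $\mc V_{\al,\ka}$ and $\mc V_{-\al,\ka}$, so it preserves the line $\mc I_{2n-1}(\ka)$. It fixes the leading term of $I_{2n-1}$, and hence $s_\al I_{2n-1}=I_{2n-1}$ in $\mc F$.

The two modules are obtained from Fock modules over $\pi_\ka$ by using the Virasoro fields of $\al$ and of $-\al$. So the charge acts on them by the cylinder zero modes of $I_{2n-1}$ and $s_\al I_{2n-1}$, respectively. In both cases
\[
Y^{\rm cyl}(b_\al,x)=\sqrt{2\ka}\,\Big(P+\sum_{n\ne0}a_ne^{-nx}\Big).
\]
This field determines all cylinder fields through derivatives and operator products. So the two operators coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vir}]
Write $M=M(c,\Delta)$ and $L=L(c,\Delta)$. It suffices to embed $L_N$ into $M_N$ as a module over the charges. Indeed, $L_N$ is then cocyclic by Theorem \ref{thm:verma}. It is also cyclic by \eqref{eq:dual}, because $L$ is isomorphic to its contragredient.

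The weight $\Delta$ determines $P$ up to sign. Suppose first that the sign can be chosen so that $P\ne P_{j,l}$ for all $j,l\ge1$. Then $M\cong F(P,\varrho)$ by \eqref{eq:det}. By Lemma \ref{lem:even}, $M$ and its contragredient are isomorphic as graded modules over the charges. The contragredient contains $L$, which gives the embedding.

If both $P$ and $-P$ occur among the $P_{j,l}$, then $\ka$ is a positive rational number. The hypothesis on $c$ forces $\ka=1$. So it remains to treat $c=1$ and $\Delta=m^2/4$ with $m\in\mathbb Z_{\ge0}$.

\medskip

Put $P=m/\sqrt2+s$, and let $s$ and $\varrho$ vary near $0$. We identify all the Verma modules by their PBW bases. At $s=\varrho=0$, the space $F$ is a weight space of a level one $\widehat{\mathfrak{sl}}_2$-module, and
\[
F=\bigoplus_{k\ge0}F^k,\qquad F^k\cong L\big(1,(\tfrac m2+k)^2\big),\qquad \sum_{i\ge k}\dim F^i_N=\mathsf p\big(N-k(k+m)\big).
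\]
Here $F^k$ is the part of $F$ of $\mathfrak{sl}_2$-spin $\frac m2+k$, see \cite{Se,KR}. Each $a_n$ belongs to a triplet of operators of spin one, so $a_nF^k\subset F^{k-1}+F^k+F^{k+1}$.

Let $\pr_k$ now denote the projection onto $F^k$. By \eqref{eq:fock}, the polynomial $\pr_k\circ\phi$ in $s,\varrho$ has no terms of order less than $k$. From here on we evaluate at $\varrho=0$, and write $\dot\phi=\pa\phi/\pa\varrho$. With $\Lambda=\sum_ks^k\pr_k$ we get
\[
\phi=\Lambda U,\qquad s\dot\phi=\Lambda V,
\]
where $U$ and $V$ are polynomial in $s$ in each grade. In grade $N$, both $\det\Lambda$ and $\det\phi$ vanish at $s=0$ to order $\sum_{k\ge1}\mathsf p(N-k(k+m))$. Thus $U(0)$ is invertible, and
\[
K=s\,\phi^{-1}\dot\phi=U^{-1}V
\]
is regular at $s=0$. The charges are even in $\varrho$ on $M$, because there they depend only on $c$ and $\Delta$. They are even in $\varrho$ on $F$ by Lemma \ref{lem:even}. So both $\phi$ and $\dot\phi$ intertwine the charges, and $K(0)$ commutes with them.

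To find the eigenvalues of $K(0)$, consider the operator
\[
G=\phi K\phi^{-1}=\Lambda VU^{-1}\Lambda^{-1}
\]
on the grades at most $N$ of $F$. Differentiating $\phi L_n=L_n\phi$ in $\varrho$ gives $[G,L_n]=-s\,n\,a_n$. Let $e\ge0$ be minimal such that $s^eG$ is regular at $s=0$. The value of $s^eG$ at $s=0$ commutes with the $L_n$ within these grades. The $F^k$ are irreducible and begin in different grades, so this value is a scalar on each $F^k$. The diagonal blocks of $G$ equal those of $VU^{-1}$ and are regular. Hence $e=0$ and $G(0)=\sum_kw_k\pr_k$ for some numbers $w_k$.

The trace of $G$ in a given grade is $s\,\pa_\varrho\log\det\phi$. At $\varrho=0$ we have $\pa_\varrho P_{j,l}=-(j+l)/2$. So \eqref{eq:det} gives
\[
\sum_{k\ge0}w_k\dim F^k_{N'}=\sum_{k\ge1}\Big(k+\frac m2\Big)\,\mathsf p\big(N'-k(k+m)\big),\qquad 0\le N'\le N .
\]
Therefore $w_k=\sum_{i=1}^k(i+\frac m2)$ for every $k$ occurring in these grades. In particular, $w_k=0$ only for $k=0$.

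In grade $N$, the operators $K(0)$ and $G(0)$ have the same characteristic polynomial. So the generalized kernel $E\subset M_N$ of $K(0)$ has dimension $\dim F_N^0=\dim L_N$. At $s=0$ the image of $\phi$ is $F^0\cong L$, and $\phi K(0)=G(0)\phi=0$. Since $M_N=E+\operatorname{im}K(0)$, the map $\phi$ sends $E$ onto $L_N$, and by dimension it is an isomorphism. The subspace $E$ is stable under the charges, so this is the required embedding.
\end{proof}

\end{document}
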